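\documentclass[letterpaper]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{mathptmx}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\free}{\mathbb{F}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\cs}{\mathcal{CS}}
\newcommand{\os}{\mathcal{X}}
\newcommand{\osbar}{\overline{\os}}
\newcommand{\spine}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Out}{Out}
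\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rk}

\begin{document}

\title{\textbf{\Large Undistorted subgroups of $\Out(\free)$ and convex cocompactness}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated subgroup of $\Out(\free)$ is convex cocompact if and only if it is undistorted and all of its infinite order elements are fully irreducible. This is the free group analog of a theorem of Bestvina, Bromberg, Kent and Leininger. It follows that a subgroup quasi-isometrically embeds into the co-surface graph exactly when it is undistorted and purely loxodromic. For hyperbolic extensions of $\free$ we show that undistortion is automatic, so that full irreducibility alone characterizes convex cocompactness. This strengthens the width criterion of Dowdall and Taylor and gives a converse to their Scott--Swarup theorem. These results come from a description of all the quasigeodesics in $\Out(\free)$ that project to quasigeodesics in the free factor complex.
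\end{abstract}

\section{Introduction}

Fix a free group $\free$ of rank $r\ge 3$. A finitely generated subgroup $\Gamma\le\Out(\free)$ is \define{convex cocompact} if it \define{qi-embeds} into the free factor complex $\fc$, meaning that its orbit maps are quasi-isometric embeddings \cite{HH}. Dowdall and Taylor \cite{DT1} showed that if such a group is also purely atoroidal, then its preimage $E_\Gamma\le\Aut(\free)$ is a hyperbolic extension of $\free$. In \cite{DT2} they introduced the co-surface graph $\cs$ in order to describe these groups and their extensions more precisely. To state their results, recall that an element of $\free$ is \define{simple} if it lies in a proper free factor. In a hyperbolic extension $1\to\free\to E\to Q\to 1$, the \define{width} of a nontrivial element of $\free$ is the diameter of the image in $Q$ of its axis in $E$.

\begin{theorem}[{Dowdall--Taylor \cite[Theorems 4.12, 7.9 and 8.1]{DT2}}]\label{th:DT}
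Let $\Gamma\le\Out(\free)$ be finitely generated.
\begin{enumerate}
\item $\Gamma$ qi-embeds into $\cs$ if and only if it is purely atoroidal and convex cocompact.
\item In that case, every finitely generated infinite index subgroup of $\free$ is quasiconvex in $E_\Gamma$.
\item If $\Gamma$ is the image of $Q$ for a hyperbolic extension $1\to\free\to E\to Q\to 1$, then $\Gamma$ is convex cocompact if and only if the simple elements of $\free$ have uniformly bounded width.
\end{enumerate}
\end{theorem}

\noindent Part (2) was also proved by Mj and Rafi \cite{MR}. Convex cocompactness has been characterized as well by a strong Morse property \cite{HH} and by strong contraction \cite{DT3} of geodesics in Outer space. Each of these criteria asks for some uniform form of negative curvature in advance.

A convex cocompact group has two much weaker properties. It is \define{undistorted}, meaning that its inclusion into $\Out(\free)$ is a quasi-isometric embedding for the word metrics. It is also \define{purely fully irreducible}, meaning that no infinite order element fixes the conjugacy class of a proper free factor. For mapping class groups, Bestvina, Bromberg, Kent and Leininger \cite{BBKL} proved that the corresponding two properties already imply convex cocompactness. Their proof rests on the Masur--Minsky distance formula, for which no analog is known in $\Out(\free)$. Our main result is that the theorem nevertheless holds.

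\begin{theorem}[Convex cocompactness]\label{th:main}
A finitely generated subgroup of $\Out(\free)$ is convex cocompact if and only if it is undistorted and purely fully irreducible.
\end{theorem}

For example, convex cocompact subgroups are stable \cite{ADT} and stable subgroups are undistorted by definition. Hence the convex cocompact subgroups are precisely the stable, purely fully irreducible ones. Theorem~\ref{th:main} also removes the factor complex from Theorem~\ref{th:DT}(1).

\begin{corollary}[Qi-embedding into $\cs$]\label{cor:cs}
A finitely generated subgroup of $\Out(\free)$ qi-embeds into $\cs$ if and only if it is undistorted and each of its infinite order elements is fully irreducible and atoroidal.
\end{corollary}

The monodromy of a hyperbolic extension is always undistorted (Lemma~\ref{lem:undistorted}). We can therefore replace the uniform bound in Theorem~\ref{th:DT}(3) by a purely algebraic condition, and we obtain the converse of Theorem~\ref{th:DT}(2) along the way.

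\begin{theorem}[Hyperbolic extensions]\label{th:extensions}
Let $1\to\free\to E\to Q\to 1$ be a hyperbolic extension and let $\Gamma$ be the image of $Q$ in $\Out(\free)$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is convex cocompact.
\item $\Gamma$ qi-embeds into $\cs$.
\item The simple elements of $\free$ have uniformly bounded width.
\item Every finitely generated infinite index subgroup of $\free$ is quasiconvex in $E$.
\item Every proper free factor of $\free$ is quasiconvex in $E$.
\item $\Gamma$ is purely fully irreducible.
\end{enumerate}
\end{theorem}

\noindent The new content is that each of (4), (5) and (6) implies (1). No uniformity is assumed in these three conditions, and $Q$ need not be free.

We deduce all of this from a statement about individual paths. As a model for $\Out(\free)$ we use a graph $\spine$ whose vertices are those of the spine of Outer space. For a marked graph $G$ and a free factor $A$, let $\vol(A\vert G)$ be the number of edges in the core of the cover of $G$ corresponding to $A$.

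\begin{definition}
Let $M\colon\N\to\N$ be a function. A sequence $(G_t)$ of marked graphs is \define{$M$--transient} if, for every proper free factor $A$ and every $L\in\N$, there are at most $M(L)$ indices $t$ with $\vol(A\vert G_t)\le L$.
\end{definition}

\begin{theorem}[Progress in $\fc$]\label{th:paths}
For all $K$ and $M$ there is $K'$ such that every $M$--transient $K$--quasigeodesic $(G_t)$ in $\spine$ projects to a parameterized $K'$--quasigeodesic in $\fc$. Conversely, if a $K$--quasigeodesic in $\spine$ projects to a $K'$--quasigeodesic in $\fc$, then it is $M$--transient for a function $M$ depending only on $K'$ and $r$.
\end{theorem}

\paragraph{Outline of the proof.}
We consider marked graphs that fold onto $G_t$ and transport them as $t$ varies (\S\ref{sec:transport}). The transport is a version of the combing by collapse and expansion of Handel and Mosher \cite{HM2}. In \S\ref{sec:slow} we show that, over a transient path, a transported graph moves arbitrarily slowly in $\spine$ as long as it has many edges. Since the path itself moves at a definite speed, this lets us assign to such a graph an \emph{age}, the time that it needs to shrink back to the path. A variant of the Lipschitz retraction onto the stabilizer of a free splitting \cite{HM1} then shows that graphs with a common splitting have nearly the same age.

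In \S\ref{sec:filling} we prove a combinatorial statement about folding, modeled on the Two Over All Theorem of \cite{HM3} but with a hypothesis that does not refer to distance in the free splitting complex. It implies that some edge of each old graph runs over all the edges of a slightly younger one. In \S\ref{sec:alignment} we use this repeatedly to double the lifetime of an edge under transport, until we find edges that never disappear. These force the path to stay near a geodesic in $\fc$. Finally, in \S\ref{sec:cc}, a recurrence argument in the spirit of \cite{GH,GHL} shows that the path cannot stall there. The pigeonhole argument that passes from groups to transient paths is like the one in \cite{BBKL}.

We do not know whether the hypothesis of undistortion in Theorem~\ref{th:main} can be dropped.

\begin{question}
Is every finitely generated, purely fully irreducible subgroup of $\Out(\free)$ convex cocompact?
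\end{question}

\noindent A positive answer would settle, for once-punctured surfaces, the corresponding question of Farb and Mosher \cite{FM} about purely pseudo-Anosov groups. By the results above, a counterexample must be distorted and cannot have a hyperbolic extension $E_\Gamma$.

\section{Background}\label{sec:background}

Throughout, $q=3r-3$, and all constants are allowed to depend on $r$. Free factors are nontrivial and are usually considered up to conjugacy.

\subsection{Marked graphs}

A \define{marked graph} is a finite connected graph $Y$ without valence one vertices, together with an identification of $\pi_1(Y)$ with $\free$ up to inner automorphisms. Vertices of valence two are allowed. Every edge has length one, and $\vol(Y)$ is the number of edges. An \define{arc} is a nonempty reduced edge path whose interior vertices all have valence two, and a \define{natural edge} is a maximal arc. Up to orientation there are at most $q$ natural edges.

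The vertices of $\spine$ are the marked graphs without valence two vertices, up to isomorphism. Two of them are adjacent if one is obtained from the other by collapsing a single non-loop edge. The graph $\spine$ is connected and locally finite, and $\Out(\free)$ acts on it properly and cocompactly \cite{CV}. Orbit maps $\Out(\free)\to\spine$ are thus quasi-isometries. We write $d$ for the metric on $\spine$, and we apply it to arbitrary marked graphs by forgetting valence two vertices. Collapsing a forest moves a marked graph a distance at most $q$. For any free factor $A$, the number $\vol(A\vert G)$ changes by a factor of at most $2$ along an edge of $\spine$.

An edge $e$ of $Y$ determines a one-edge free splitting of $\free$, obtained from the universal cover by collapsing all edges that do not lie over $e$. We say that $Y$ \define{exhibits} this splitting. All edges of an arc determine the same splitting.

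\subsection{The factor complex and Outer space}

The projection $\pi(Y)\subset\fc$ is the set of proper free factors that are fundamental groups of connected subgraphs of $Y$. It has uniformly bounded diameter, and $\pi\colon\spine\to\fc$ is coarsely Lipschitz. Set $d_\fc(Y,Y')=\diam(\pi(Y)\cup\pi(Y'))$. If $Y$ and $Y'$ exhibit a common splitting, then $\pi(Y)\cap\pi(Y')$ contains its vertex groups, so $d_\fc(Y,Y')$ is uniformly bounded.

Rescaling a marked graph to volume one gives a point of Outer space $\os$, which carries the Lipschitz metric $d_\os$. Let $\osbar$ be the compactification of $\os$ by projective classes of very small trees. We use the following results, in which the definition of an arational tree will play no role.

\begin{theorem}[{Bestvina--Feighn \cite[\S9]{BF}}]\label{th:BF}
The complex $\fc$ is hyperbolic, and directed geodesics of $\os$ project to uniform unparameterized quasigeodesics in $\fc$. An element of $\Out(\free)$ is loxodromic on $\fc$ if and only if it is fully irreducible.
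\end{theorem}

\begin{theorem}[Bestvina--Reynolds \cite{BR}, Hamenst\"adt \cite{Ham}]\label{th:BR}
If a sequence in $\os$ converges in $\osbar$ to an arational tree, then its projection to $\fc$ converges to a point of $\partial\fc$.
\end{theorem}

\begin{theorem}[{Reynolds \cite{Rey}, Horbez \cite{Hor}; see \cite[Theorem 12.6]{GH} and \cite{GHL}}]\label{th:witness}
There is an $\Out(\free)$--equivariant Borel map $w$ that assigns to each point of $\osbar$ that is not an arational tree a nonempty finite set of conjugacy classes of proper free factors.
\end{theorem}

\subsection{Morphisms}

A \define{morphism} $Y\to G$ of marked graphs is a homotopy equivalence that respects the markings and sends vertices to vertices and edges to edges. Morphisms are surjective, so they do not increase volume. A morphism is \define{foldable} if each vertex of $Y$ has two directions with distinct images. An edge path in $Y$ is \define{legal} if its image is reduced. For a foldable morphism, every arc is legal, every edge lies on a bi-infinite legal path, and there is a legal loop.

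If a composition of morphisms is foldable, then so is each factor. Every foldable morphism is a composition of \define{folds}, each of which identifies two edges with a common initial vertex and the same image \cite{Sta}. Foldability ensures that the intermediate graphs have no valence one vertices.

A \define{graph over $G$} is a marked graph with a foldable morphism to $G$. For two graphs over $G$, we write $Y\ge Z$ if there is a morphism $Y\to Z$ commuting with the maps to $G$. Thus $Y\ge G$ always. Since there are finitely many possibilities up to the action of $\Out(\free)$, the distance $d(Y,G)$ is bounded in terms of $\vol(Y)$.

\begin{lemma}\label{lem:between}
If $Y\ge Z$ are graphs over $G$, then $\pi(Z)$ is uniformly close to any geodesic of $\fc$ joining $\pi(Y)$ to $\pi(G)$.
\end{lemma}
\begin{proof}
After rescaling, the morphism $Y\to Z$ stretches every edge and every legal loop by $\vol(Y)/\vol(Z)$. Hence $d_\os(Y,Z)=\log(\vol(Y)/\vol(Z))$, and similarly for the other two pairs. It follows that $Z$ lies on a directed geodesic from $Y$ to $G$, and Theorem~\ref{th:BF} applies.
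\end{proof}

\section{Transport along a path}\label{sec:transport}

In this section $(G_t)$ is any edge path in $\spine$, indexed by an interval of integers that we call \define{times}. For each pair of consecutive times we fix a collapse map from one of the two graphs to the other. We explain how to carry graphs over $G_t$, and paths in $G_t$, from one time to another.

\subsection{Trajectories}

Suppose that $G\to G'$ collapses an edge $e$ with endpoints $v_1\ne v_2$ to a vertex $v$. The directions at $v$ are partitioned as $D_1\sqcup D_2$ according to whether they come from $v_1$ or $v_2$.

Let $Y$ be a graph over $G$. The edges of $Y$ over $e$ form a forest, and we let $\kappa Y$ be the result of collapsing it. A legal path has no two consecutive edges over $e$, and it projects to a legal path in $\kappa Y$. Hence $\kappa Y$ is a graph over $G'$. If a component of the forest has more than one edge, then each of its edges meets another one in an illegal turn, necessarily at a vertex of valence at least three. Therefore
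\begin{equation}\label{eq:fibers}
\text{the preimage in $Y$ of a vertex of $\kappa Y$ is a tree with at most $2q$ edges.}
\end{equation}

Conversely, let $Y'$ be a graph over $G'$ and let $y$ be a vertex over $v$. If $y$ has directions over both $D_1$ and $D_2$, split it into two vertices joined by a new edge over $e$, and attach the directions over $D_i$ to the vertex over $v_i$. If all directions at $y$ lie over a single $D_i$, send $y$ to $v_i$. Doing this for every such $y$ produces a graph $\beta Y'$ over $G$.

\begin{lemma}\label{lem:kappa_beta}
The operations $\kappa$ and $\beta$ preserve the order $\ge$. Moreover $\kappa\beta Y'=Y'$ and $Y\ge\beta\kappa Y$.
\end{lemma}
\begin{proof}
A morphism over $G$ descends to the collapsed graphs. A morphism over $G'$ sends each vertex that is split to a vertex that is split, so it extends over the new edges. The identity $\kappa\beta Y'=Y'$ is clear. Finally, an edge of $Y$ over $e$ lies in the middle of a legal path of length three, whose outer edges give directions over both $D_1$ and $D_2$. The vertex of $\kappa Y$ to which this edge collapses is therefore split in $\beta\kappa Y$. Sending the edge to the resulting new edge defines a morphism $Y\to\beta\kappa Y$.
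\end{proof}

\begin{definition}
A \define{trajectory} is a sequence of graphs $Y_t$ over $G_t$ such that $Y_{t'}=\kappa Y_t$ whenever $t,t'$ are consecutive times, in either order, and $G_{t'}$ is the collapse of $G_t$.
\end{definition}

Consecutive graphs of a trajectory are at distance at most $q$. Given a graph $Y$ over $G_t$ and a time $s$, which may be earlier or later than $t$, let $\Phi_{t,s}Y$ be the graph over $G_s$ obtained by applying $\kappa$ or $\beta$ once for each edge of the path from $G_t$ to $G_s$. Since $\kappa\beta$ is the identity, $s\mapsto\Phi_{t,s}Y$ is a trajectory. Lemma~\ref{lem:kappa_beta} and induction on $|s-t|$ give the following.

\begin{lemma}\label{lem:dominate}
If $(Y_s)$ is a trajectory and $Z\le Y_t$, then $\Phi_{t,s}Z\le Y_s$ for all $s$. In particular, $\Phi_{t,s}$ preserves order and $\Phi_{s,t}\Phi_{t,s}Z\le Z$.
\end{lemma}

\subsection{Survival of paths}

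Return to the collapse $G\to G'$. For a reduced edge path $\gamma$ in $G$, let $\kappa\gamma$ be the reduced, possibly empty, path in $G'$ obtained by deleting all occurrences of $e^{\pm1}$. For a reduced path $\gamma'$ in $G'$, let $\beta\gamma'$ be the shortest reduced path in $G$ with $\kappa\beta\gamma'=\gamma'$. So $\beta$ inserts $e^{\pm1}$ where it is needed, and never at the two ends. Composing these operations defines $\Phi_{t,s}\gamma$ for a reduced path $\gamma$ in $G_t$. We say that $\gamma$ \define{survives} to time $s$ if $\Phi_{t,s}\gamma$ is nonempty. A path \define{contains} another if it has it, or its reverse, as a subpath.

\begin{lemma}\label{lem:survival}
Let $\gamma$ be a reduced path in $G_t$, and let $(Y_s)$ be a trajectory.
\begin{enumerate}
\item If $\gamma$ contains $\gamma'$, then $\Phi_{t,s}\gamma$ contains $\Phi_{t,s}\gamma'$. If $\gamma$ has length at least $2^{|s-t|}$, then it survives to time $s$.
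\item If $\gamma$ is the image of an arc of $Y_t$ and survives to time $s$, then $\Phi_{t,s}\gamma$ is the image of an arc of $Y_s$ that determines the same splitting.
\item If the natural edges of $Y_t$ whose images do not survive to time $s$ form a forest, then $d(Y_t,Y_s)\le 2q$.
\item If $\gamma=\gamma_1\gamma_2\gamma_3$, and $\gamma_1$ and $\gamma_3$ survive to time $s$, then $\Phi_{s,t}\Phi_{t,s}\gamma$ contains $\gamma_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (1) is clear. For the second, a reduced path cannot cross the non-loop edge $e$ twice in a row, so $|\kappa\gamma|\ge\lfloor|\gamma|/2\rfloor$.

For (2) and (3), consider one collapse $Y\to\kappa Y$. Deleting the edges over $e$ from an arc of $Y$ leaves an arc of $\kappa Y$, provided that something remains. In the other direction, the preimage of a valence two vertex of $\kappa Y$ is a tree with exactly two outgoing directions. Since $Y$ has no valence one vertices and arcs are legal, this tree is either a valence two vertex or a single edge with valence two endpoints. Thus an arc of $\kappa Y$ with image $\gamma'$ lifts to an arc of $Y$ with image $\beta\gamma'$. In both directions, the collapse takes the arc of $Y$ onto the arc of $\kappa Y$ by shrinking some, but not all, of its edges.

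Now take any family of surviving arcs with disjoint interiors, and form an $\free$--tree from the universal cover by collapsing every edge that does not lie over them. By the previous paragraph, this tree does not change, up to subdivision, as we pass from time $t$ to time $s$. For a single arc this gives (2). For the family of all surviving natural edges in (3), the action on the tree is free. So $Y_t$ and $Y_s$ have a common forest collapse, which gives (3).

For (4), let $u$ be a time between $t$ and $s$. The path $\Phi_{t,u}\gamma$ begins with $\Phi_{t,u}\gamma_1$ and ends with $\Phi_{t,u}\gamma_3$. Let $\mu_u$ be its subpath from the last edge of the former to the first edge of the latter, inclusive. If $u'$ is the time next to $u$ in the direction of $s$, we claim that $\Phi_{u',u}\mu_{u'}$ contains $\mu_u$. When $G_u$ is the collapse of $G_{u'}$, we have $\mu_{u'}=\beta\mu_u$ and hence $\kappa\mu_{u'}=\mu_u$. When $G_{u'}$ is the collapse of $G_u$, the path $\beta\mu_{u'}$ is the subpath of $\Phi_{t,u}\gamma$ from the last uncollapsed edge of $\Phi_{t,u}\gamma_1$ to the first uncollapsed edge of $\Phi_{t,u}\gamma_3$, and this contains $\mu_u$. The claim follows. By (1) and induction, $\Phi_{s,t}\mu_s$ contains $\mu_t$, which contains $\gamma_2$.
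\end{proof}

\subsection{The trajectory of a splitting}

The following construction is a variant of the Lipschitz retraction of Handel and Mosher \cite{HM1}. Let $S$ be the Bass--Serre tree of a one-edge free splitting. Fix an edge $e_S$ of $S$ and let $A_1,A_2$ be the stabilizers of its endpoints. These are proper free factors with $A_1\cap A_2=1$, so $\partial A_1$ and $\partial A_2$ are disjoint in $\partial\free$. Fix points $\xi_1\in\partial A_2$ and $\xi_2\in\partial A_1$.

Given a vertex $G$ of $\spine$, let $T_i$ be the minimal $A_i$--invariant subtree of the universal cover $\widetilde G$, and let $x_i$ be the vertex of $T_i$ closest to $\xi_i$. Build a new tree from $S$ as follows. Replace each vertex by a copy of the minimal subtree of its stabilizer in $\widetilde G$. Replace each edge $g\cdot e_S$ by a copy of the possibly degenerate segment $g\cdot[x_1,x_2]$, attached at $gx_1\in gT_1$ and $gx_2\in gT_2$. The resulting $\free$--tree maps equivariantly to $\widetilde G$, and the map is injective on each piece. Its quotient is therefore a graph over $G$, which we call $P_S(G)$.

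\begin{lemma}\label{lem:retraction}
The graphs $P_S(G)$ have the following properties.
\begin{enumerate}
\item $\vol(P_S(G))\ge\vol(A_1\vert G)$, and $P_S(G)$ is obtained from a marked graph exhibiting $S$ by collapsing at most one edge.
\item If $G$ exhibits $S$, then $\vol(P_S(G))\le 4q$. In particular, $d(G,P_S(G))$ is then uniformly bounded.
\item For every edge path $(G_t)$, the sequence $(P_S(G_t))$ is a trajectory. In particular, $P_S$ is $q$--Lipschitz on $\spine$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is immediate from the construction. In (2), the cores of the vertex groups are disjointly embedded in $G$, so they contribute at most $q$ edges. The trees $T_1$ and $T_2$ are separated by a lift of the edge determining $S$, and each is within distance $q$ of that lift. By the choice of $\xi_i$, the segment $[x_1,x_2]$ is the bridge between them, so it has length at most $2q+1$.

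For (3), a collapse $\widetilde G\to\widetilde G'$ maps $T_i$ onto the corresponding subtree $T_i'$. It maps the ray from $x_i$ to $\xi_i$ onto a ray that meets $T_i'$ only in its initial point. Hence it sends $x_i$ to $x_i'$ and $[x_1,x_2]$ onto $[x_1',x_2']$. Thus $\kappa P_S(G)=P_S(G')$.
\end{proof}

\section{Large graphs move slowly}\label{sec:slow}

We now bring in transience. Its effect is that a trajectory of large volume rarely has a short loop, while a graph without short loops needs a long time to change.

\begin{proposition}[Slow motion]\label{prop:slow}
For all $M$ and $\epsilon>0$ there are $H$ and $C$ with the following property. If $(Y_t)$ is a trajectory over an $M$--transient edge path and $\vol(Y_t)>H$ for all $t_0<t<t_1$, then
\[d(Y_{t_0},Y_{t_1})\le\epsilon(t_1-t_0)+C.\]
\end{proposition}
\begin{proof}
Let $I$ be the set of times strictly between $t_0$ and $t_1$. Call $t\in I$ \define{$(k,L)$--thin} if $Y_t$ has a connected subgraph of rank $k$ with at most $L$ edges. Let $b_k(L)$ be the number of such times.

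\begin{claim*}
For all $1\le k\le r$, $L\in\N$ and $\eta>0$ there are $H$ and $C$, depending only on these data and $M$, such that $b_k(L)\le\eta|I|+C$ whenever $\vol(Y_t)>H$ for all $t\in I$.
\end{claim*}

We use downward induction on $k$. The only connected subgraph of $Y_t$ of rank $r$ is $Y_t$ itself, so for $k=r$ we may take $H=L$.

Let $k<r$. Choose a positive integer $m\ge 2rM(L)/\eta$ and set $L'=(r+1)(2q+1)^mL$. Suppose that $t\in I$ and that the window $I\cap[t,t+m)$ contains more than $rM(L)$ times that are $(k,L)$--thin. At each such time $s$, the small subgraph of $Y_s$ determines a free factor $B$ of rank $k$. This subgraph folds onto a graph containing the core of the $B$--cover of $G_s$, so $\vol(B\vert G_s)\le L$. By transience, at least $r+1$ distinct conjugacy classes $B_0,\dots,B_r$ arise in this way.

Carry the corresponding subgraphs to $Y_t$ by taking images and preimages under the collapse maps of the trajectory. They remain connected, and their fundamental groups can only grow. By \eqref{eq:fibers}, each move multiplies the number of edges by at most $2q+1$. Their union $U\subset Y_t$ therefore has at most $L'$ edges. A free factor that lies in a free factor of no greater rank is equal to it. So if every component of $U$ had rank at most $k$, each $B_j$ would be the fundamental group of a component. This is impossible, because $U$ has at most $r$ noncontractible components. Hence some component has rank greater than $k$, and $t$ is $(k+1,L')$--thin.

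Every time of $I$, other than the first $m-1$, lies in exactly $m$ windows. Counting thin times in all windows gives
\[m\,(b_k(L)-m)\le rM(L)\,|I|+m\,b_{k+1}(L').\]
Thus $b_k(L)\le\frac\eta2|I|+b_{k+1}(L')+m$. The inductive hypothesis for $L'$ and $\eta/2$ completes the proof of the claim.

Now choose an integer $p\ge 4q/\epsilon$, and apply the claim with $k=1$, $L=2^pq$ and $\eta=\epsilon/2q$. If $t\in I$ is not $(1,L)$--thin, then the natural edges of $Y_t$ of length less than $2^p$ form a forest. By Lemma~\ref{lem:survival}(1,3), we then have $d(Y_t,Y_s)\le 2q$ whenever $|s-t|\le p$. Travel from $t_0$ to $t_1$, advancing by one unit from $t_0$ and from each thin time, and by $p$ units (or to $t_1$) from every other time. This gives
\[d(Y_{t_0},Y_{t_1})\le q+q\,b_1(L)+2q\big(|I|/p+1\big)\le\epsilon|I|+qC+3q.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:slow}
For all $M$ and $\epsilon>0$ there is $C$ such that, for every $M$--transient edge path $(G_t)$ and every one-edge free splitting $S$,
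\[d(P_S(G_s),P_S(G_t))\le\epsilon|s-t|+C.\]
\end{corollary}
\begin{proof}
Let $H$ be an integer as in Proposition~\ref{prop:slow}. By Lemma~\ref{lem:retraction}, the trajectory $(P_S(G_t))$ has volume at most $H$ at no more than $M(H)$ times. Cut it at these times and apply the proposition to each piece.
\end{proof}

\section{Filling edges}\label{sec:filling}

This section concerns a single foldable morphism. Call a morphism $Y\to Z$ a \define{step} if some edge of $Z$ has exactly one preimage. Every fold is a step. The two graphs of a step exhibit a common splitting. Indeed, the distinguished edge and its preimage determine Bass--Serre trees, and the induced map between these is bijective on edges and hence an isomorphism.

\begin{proposition}[Filling edges]\label{prop:filling}
There is $n_*=n_*(r)\ge1$ with the following property. Suppose that a foldable morphism $W\to Z$ is not a composition of at most $n_*$ steps. Then $W$ has a natural edge whose image is a concatenation $\gamma_1\gamma_2\gamma_3$ in which each $\gamma_i$ contains every natural edge of $Z$.
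\end{proposition}

\begin{lemma}\label{lem:multiplicity}
If $Y\to Z$ is foldable and some edge $e$ of $Z$ has $m$ preimages, then $Y\to Z$ is a composition of at most $2m-1$ steps.
\end{lemma}
\begin{proof}
If $m=1$ the morphism is a step. Otherwise, fold edges that do not lie over $e$ for as long as possible. Together these folds form one step. The remaining morphism is not an isomorphism, so it admits a fold, necessarily of two edges over $e$. This is a second step, and it reduces $m$ by one.
\end{proof}

We also use the following observation. Cutting a reduced path at the vertices of valence at least three divides it into natural edges and at most two further arcs. So if $e$ is an edge of a natural edge $\rho$, all but at most two of the crossings of $e$ by the path occur within complete traversals of $\rho$.

Finally, the noncontractible components of a subgraph determine a free factor system. These systems are partially ordered by inclusion up to conjugacy. The quantity $\sum(2\rank(B)-1)$, summed over the factors $B$ of a system, is strictly increasing for this order and is less than $2r$.

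\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Factor $W\to Z$ into folds and set $Y_0=W$. Given $Y_i$, let $Y_{i+1}$ be the first later graph in the fold sequence for which $Y_i\to Y_{i+1}$ is not a composition of at most $20q$ steps. This morphism is then a composition of $20q+1$ steps. By taking $n_*$ large, we can thus ensure that $Y_0,\dots,Y_k$ are defined for any prescribed $k=k(r)$.

By Lemma~\ref{lem:multiplicity}, each edge of $Y_{i+1}$ has more than $10q$ preimages in $Y_i$. Since $Y_i$ has at most $q$ natural edges, the observation above shows that
\begin{equation}\label{eq:nine}
\text{each natural edge of $Y_{i+1}$ is traversed at least nine times by some natural edge of $Y_i$.}
\end{equation}

Choose one edge in each natural edge of $Z$, and let $\Pi$ be the set of chosen edges. The \define{type} of a natural edge of $Y_i$ is the set of elements of $\Pi$ crossed by its image in $Z$. It suffices to find a natural edge of $Y_1$ of type $\Pi$. Indeed, by \eqref{eq:nine} some natural edge of $W$ then splits into three subpaths whose images each cross every element of $\Pi$ at least three times. Each of these images contains every natural edge of $Z$.

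Suppose then that no natural edge of $Y_1$ has type $\Pi$. Let $\mathcal T_i$ be the collection of all subsets of types of natural edges of $Y_i$. By \eqref{eq:nine} we have $\mathcal T_{i+1}\subset\mathcal T_i$, so $\Pi\notin\mathcal T_i$ for $i\ge1$. For $\tau\subsetneq\Pi$, let $U_i^\tau$ be the subgraph of $Y_i$ obtained by deleting the open edges that map to $\Pi\setminus\tau$. Since $U_i^\tau$ maps into $U_{i+1}^\tau$, its free factor system $\mathcal B_i^\tau$ increases with $i$. The data $\mathcal T_i$ and $(\mathcal B_i^\tau)_\tau$ therefore change at most $(2r+1)2^q$ times in all. If $k$ is large enough, there is an $i\ge2$ for which they agree at $i-1$, $i$ and $i+1$.

Let $\tau$ be a maximal element of $\mathcal T_i$. Choose a natural edge $\rho$ of $Y_{i+1}$ of type $\tau$ and an edge $e$ of $\rho$. We first show that any natural edge $\sigma$ of $Y_i$ that traverses $\rho$ lies in a noncontractible component of $U_i^\tau$. By \eqref{eq:nine}, $\sigma$ is traversed more than once by a natural edge $\sigma'$ of $Y_{i-1}$. The type of $\sigma'$ contains $\tau$, so by maximality it equals $\tau$. The image of $\sigma'$ is therefore a reduced path in $U_i^\tau$ that crosses $\sigma$ more than once. This cannot happen in a tree.

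Next, factor our morphism as $Y_i\to V\to Y_{i+1}$ by folding edges of $U_i^\tau$ for as long as possible. The edges over $\Pi\setminus\tau$ are untouched, so $Y_i\to V$ is a step. The image $U\subset V$ of $U_i^\tau$ immerses into $U_{i+1}^\tau$. Its free factor system lies between $\mathcal B_i^\tau$ and $\mathcal B_{i+1}^\tau$, so it equals both. Hence the noncontractible components of $U$ map to distinct components of $U_{i+1}^\tau$, each by an immersion that is an isomorphism on fundamental groups. Such an immersion is an embedding. Consequently $e$ has at most one preimage in the noncontractible components of $U$.

All but at most $2q$ preimages of $e$ in $Y_i$ lie on natural edges that traverse $\rho$, and we have seen that these map into noncontractible components of $U$. So $e$ has at most $2q+1$ preimages in $V$. By Lemma~\ref{lem:multiplicity}, $Y_i\to Y_{i+1}$ is a composition of at most $4q+2$ steps. This contradicts the choice of $Y_{i+1}$.
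\end{proof}

\section{Alignment in the factor complex}\label{sec:alignment}

Throughout this section, $G_0,\dots,G_N$ is an $M$--transient edge path in $\spine$ satisfying
\begin{equation}\label{eq:qg}
|s-t|\le K\,d(G_s,G_t)+K\qquad\text{for all $s,t$,}
\end{equation}
where $K\ge1$. We write $O(1)$ for a quantity bounded in terms of $r$, $K$ and $M$. Our goal is the following.

\begin{proposition}[Alignment]\label{prop:alignment}
Every $\pi(G_t)$ lies within distance $O(1)$ of any geodesic of $\fc$ joining $\pi(G_0)$ to $\pi(G_N)$.
\end{proposition}

\subsection{Ages}

With $n_*$ as in Proposition~\ref{prop:filling}, set
\[\epsilon=\frac{1}{400\,n_*K(2q+3)},\]
and let $H\ge 4q$ be as in Proposition~\ref{prop:slow} for $M$ and $\epsilon$. Fix a splitting $S_N$ exhibited by $G_N$ and put $P_t=P_{S_N}(G_t)$. Let $\M_t$ be the set of graphs $W$ over $G_t$ with $W\le P_t$. Since $(P_t)$ is a trajectory, Lemma~\ref{lem:dominate} shows that $\Phi_{t,s}$ maps $\M_t$ into $\M_s$ for all $s$ and $t$.

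\begin{definition}
The \define{age} of $W\in\M_t$ is the least $a\ge0$ such that $\vol(\Phi_{t,t+a}W)\le H$.
\end{definition}

Since $\vol(P_N)\le4q\le H$, the age is defined and is at most $N-t$. We have $\age(G_t)=0$, and $W\ge Z$ implies $\age(W)\ge\age(Z)$. Also $\age(\Phi_{t,t+u}W)=\age(W)-u$ for $0\le u\le\age(W)$. A graph over $G_s$ of volume at most $H$ is within $O(1)$ of $G_s$, so Proposition~\ref{prop:slow} gives
\begin{equation}\label{eq:track}
d(W,G_{t+\age(W)})\le\epsilon\age(W)+O(1)\qquad\text{for all }W\in\M_t.
\end{equation}
Corollary~\ref{cor:slow} gives $d(P_t,G_N)\le\epsilon(N-t)+O(1)$. Comparing this with \eqref{eq:track} and using \eqref{eq:qg}, we find that $N-t-\age(P_t)\le2K\epsilon(N-t)+O(1)$. In particular,
\begin{equation}\label{eq:top}
\age(P_t)\ge\tfrac12(N-t)-O(1).
\end{equation}

\begin{lemma}\label{lem:ages}
There is $a_0=O(1)$, with $a_0\ge5$, such that the following hold for every $W\in\M_t$ of age $a\ge a_0$.
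\begin{enumerate}
\item If $Z\le W$ and $Z\to Z'$ is a step over $G_t$, then $\age(Z)-\age(Z')\le a/(200n_*)$.
\item If $0\le u\le t$, then $\age(\Phi_{t,t-u}W)\ge0.99\,(a+u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $b$ and $b'$ be the ages of $Z$ and $Z'$, so that $b'\le b\le a$. Let $S$ be a splitting exhibited by both graphs. By Lemma~\ref{lem:retraction}, the map $P_S$ is $q$--Lipschitz and moves $Z$ and $Z'$ a bounded distance. Applying it to \eqref{eq:track} gives
\[d(Z,P_S(G_{t+b}))\le q\epsilon a+O(1)\qquad\text{and}\qquad d(Z',P_S(G_{t+b'}))\le q\epsilon a+O(1).\]
Corollary~\ref{cor:slow} now shows that $d(Z,Z')\le(2q+1)\epsilon a+O(1)$. Using \eqref{eq:track} again and then \eqref{eq:qg}, we obtain
\[b-b'\le K(2q+3)\epsilon a+O(1)=\frac{a}{400n_*}+O(1).\]
This proves (1) for large $a_0$.

For (2), consider the trajectory $Y_s=\Phi_{t,s}W$. Its volume exceeds $H$ for $t\le s<t+a$. Suppose that $\vol(Y_s)\le H$ for some $s<t$, and take the largest such $s$. Proposition~\ref{prop:slow} then gives $d(G_s,G_{t+a})\le\epsilon(t+a-s)+O(1)$. By \eqref{eq:qg} this forces $a\le t+a-s=O(1)$, which is false for large $a_0$. So Proposition~\ref{prop:slow} applies on all of $[t-u,t+a]$, and
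\[d(Y_{t-u},G_{t+a})\le\epsilon(a+u)+O(1).\]
Let $a'$ be the age of $Y_{t-u}$. By Lemma~\ref{lem:dominate} we have $\Phi_{t-u,t+a}Y_{t-u}\le Y_{t+a}$, so $a'\le a+u$. Comparing the last display with \eqref{eq:track} for $Y_{t-u}$ gives $a+u-a'\le2K\epsilon(a+u)+O(1)$. For large $a_0$ this is at most $(a+u)/100$.
\end{proof}

\begin{corollary}\label{cor:younger}
Let $W\in\M_t$ have age $a\ge a_0$.
\begin{enumerate}
\item There is $Z\le W$ with $0.98\,a\le\age(Z)\le0.99\,a$.
\item For every $Z\le W$ with $\age(Z)\le0.99\,a$, some natural edge of $W$ has image $\gamma_1\gamma_2\gamma_3$ in $G_t$, where each $\gamma_i$ contains the image of every natural edge of $Z$.
\end{enumerate}
\end{corollary}
\begin{proof}
Along a sequence of folds from $W$ to $G_t$, the age falls from $a$ to $0$. By Lemma~\ref{lem:ages}(1) it drops by at most $a/200$ at a time, which gives (1). The same lemma shows that the morphism $W\to Z$ in (2) is not a composition of at most $n_*$ steps. Now apply Proposition~\ref{prop:filling}.
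\end{proof}

\subsection{Edges that survive}

Say that $W\in\M_t$ \define{reaches} time $s$ if the image of some natural edge of $W$ survives to time $s$. The next lemma combines survival in the two directions from one time into a longer survival from another.

\begin{lemma}\label{lem:transfer}
Let $W\in\M_t$ have age $a\ge2a_0$. Let $s\ne t$ be a time, set $u=|s-t|$, and assume that $u\le a/10$ if $s>t$. Then there is $V\in\M_s$ with
\[\age(V)\ge\begin{cases}0.96\,a-u&\text{if }s>t,\\ 0.95\,a+0.97\,u&\text{if }s<t,\end{cases}\]
and with the following property. If $V$ reaches both $t$ and a time $s'$ such that $s$ lies between $t$ and $s'$, then $W$ reaches $s'$.
\end{lemma}
\begin{proof}
Choose $Z\le W$ as in Corollary~\ref{cor:younger}(1) and put $Z'=\Phi_{t,s}Z$. If $s>t$, then $\age(Z')\ge0.98\,a-u$. If $s<t$, then $\age(Z')\ge0.99\,(0.98\,a+u)$ by Lemma~\ref{lem:ages}(2). In both cases $\age(Z')\ge a_0$, so we may choose $V\le Z'$ as in Corollary~\ref{cor:younger}(1). The stated bounds on $\age(V)$ follow.

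Suppose that $V$ reaches $t$ and $s'$. By Corollary~\ref{cor:younger}(2), $Z'$ has a natural edge with image $\gamma=\gamma_1\gamma_2\gamma_3$, where each $\gamma_i$ contains the image of every natural edge of $V$. Hence each $\gamma_i$ survives both to time $t$ and to time $s'$. Put $\delta=\Phi_{s,t}\gamma$. By Lemma~\ref{lem:survival}(4), the path $\Phi_{t,s}\delta$ contains $\gamma_2$, so $\delta$ survives to time $s'$.

By Lemma~\ref{lem:survival}(2), $\delta$ is the image of an arc of $Z''=\Phi_{s,t}Z'$. Lemma~\ref{lem:dominate} gives $Z''\le Z\le W$, so $\age(Z'')\le0.99\,a$. Applying Corollary~\ref{cor:younger}(2) to $W$ and $Z''$, we find a natural edge of $W$ whose image contains $\delta$. This image survives to time $s'$.
\end{proof}

\begin{proposition}\label{prop:forever}
There is $x=O(1)$, with $x\ge a_0$, such that for every $t$, each $W\in\M_t$ of age at least $x$ reaches time $0$.
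\end{proposition}
\begin{proof}
For a real number $x\ge2a_0$ and an integer $1\le u\le x$, consider the statement
\begin{quote}
$(*_{x,u})$\quad For every $t$, each $W\in\M_t$ of age at least $x$ reaches both $t+u$ and $\max\{t-u,0\}$.
\end{quote}
Here $t+u\le N$, because $\age(W)\le N-t$. A graph of positive age has more than $4q$ edges, so it has a natural edge of length at least two. Thus $(*_{2a_0,1})$ holds by Lemma~\ref{lem:survival}(1).

We claim that if $u\le x/10$, then $(*_{x,u})$ implies $(*_{1.2x,\,2u})$. Let $W\in\M_t$ have age at least $1.2x$. First apply Lemma~\ref{lem:transfer} with $s=t+u$. The resulting graph $V$ has age at least $0.96\cdot1.2x-0.1x\ge x$. It therefore reaches $t$ and $t+2u$, and so $W$ reaches $t+2u$. For the other direction, if $t\le u$ then $W$ already reaches $0$ by $(*_{x,u})$. If $t>u$, apply the lemma with $s=t-u$. Now $V$ has age at least $0.95\cdot1.2x\ge x$, so it reaches $t$ and $\max\{t-2u,0\}$. Hence $W$ reaches $\max\{t-2u,0\}$. This proves the claim.

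Each use of the claim multiplies $u/x$ by $5/3$. After $O(1)$ uses we arrive at a true statement $(*_{x,u})$ with $x=O(1)$ and $u>x/10$. We show by induction on $t$ that this $x$ works. Let $W\in\M_t$ have age at least $x$. If $t\le u$, then $W$ reaches $0$ by $(*_{x,u})$. Otherwise apply Lemma~\ref{lem:transfer} with $s=t-u$. This time
\[\age(V)\ge0.95\,x+0.97\,u\ge x.\]
So $V$ reaches $t$ by $(*_{x,u})$, and it reaches $0$ by the inductive hypothesis. Therefore $W$ reaches $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alignment}]
Let $x$ be as in Proposition~\ref{prop:forever}. If $\age(P_t)<x$, then $N-t=O(1)$ by \eqref{eq:top}, and there is nothing to prove. Otherwise, factor $P_t\to G_t$ into folds and let $W$ be the last graph of the sequence with age at least $x$. Lemma~\ref{lem:ages}(1) gives $\age(W)\le2x$, so $d(W,G_t)=O(1)$ by \eqref{eq:track}.

Since $W$ reaches time $0$, Lemma~\ref{lem:survival}(2) shows that $W$ and $W_0=\Phi_{t,0}W$ exhibit a common splitting. Thus $d_\fc(G_t,W_0)=O(1)$. Because $W_0\le P_0$, Lemma~\ref{lem:between} places $\pi(W_0)$ uniformly close to a geodesic from $\pi(P_0)$ to $\pi(G_0)$. Finally, $G_N$ exhibits $S_N$, so $d_\fc(P_0,G_N)$ is uniformly bounded by Lemma~\ref{lem:retraction}(1). The proposition now follows from the hyperbolicity of $\fc$.
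\end{proof}

\section{Progress and convex cocompactness}\label{sec:cc}

To pass from alignment to linear progress, we must rule out long stays in a bounded part of $\fc$. This uses only transience. Fix a rose $R\in\spine$.

\begin{lemma}\label{lem:proper}
For all $M$ and $D$ there is $N_0$ such that every $M$--transient edge path of length at least $N_0$ has projection to $\fc$ of diameter greater than $D$.
\end{lemma}
\begin{proof}
Suppose not, and approximate the vertices of longer and longer counterexamples by points of the orbit of $R$. We obtain a finite set $\Sigma\subset\Out(\free)$, a function $M'$, a number $D'$, and arbitrarily long sequences $(g_n)$ in $\Out(\free)$ with the following properties. Each $g_n\inv g_{n+1}$ lies in $\Sigma$, the sequence $(g_nR)$ is $M'$--transient, and $d_\fc(g_mR,g_nR)\le D'$ for all $m,n$.

Let $\mathcal C$ be the closure in $\osbar$ of $\{X\in\os: d_\fc(X,R)\le D'\}$. It is compact, and by Theorem~\ref{th:BR} it contains no arational tree. Let $\Omega$ be the set of pairs $((g_n)_{n\in\Z},T)$ such that
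\begin{itemize}
\item $g_0=1$ and $g_n\inv g_{n+1}\in\Sigma$ for all $n$,
\item the sequence $(g_nR)$ is $M'$--transient, and
\item $g_n\inv T\in\mathcal C$ for all $n$.
\end{itemize}
These conditions are closed, so $\Omega$ is a compact subset of $\Sigma^\Z\times\mathcal C$. It is nonempty: translate our finite sequences so that their middle terms are the identity, pass to a limit, and take $T=R$. The shift
\[((g_n),T)\mapsto((g_1\inv g_{n+1}),\,g_1\inv T)\]
is a homeomorphism of $\Omega$, so it preserves a Borel probability measure.

The map $w$ of Theorem~\ref{th:witness} is Borel and takes countably many values. Hence $w(T)$ is constant on a subset of $\Omega$ of positive measure. By Poincar\'e recurrence there is a point of $\Omega$ such that $g_n\inv w(T)=w(g_n\inv T)=w(T)$ for infinitely many $n$. Fix $A\in w(T)$. For these $n$,
\[\vol(A\vert g_nR)=\vol(g_n\inv A\vert R)\le\max_{B\in w(T)}\vol(B\vert R).\]
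This contradicts transience.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:paths}]
Let $(G_t)$ be an $M$--transient $K$--quasigeodesic, and join consecutive terms by geodesics of $\spine$. Since $\vol(A\vert\,\cdot\,)$ changes by at most a factor of $2$ along an edge, the resulting edge path is again a transient quasigeodesic, with constants depending only on $K$ and $M$. We may therefore assume that $(G_t)$ is an edge path satisfying \eqref{eq:qg}.

Applying Proposition~\ref{prop:alignment} to its finite subpaths, we obtain $C\ge1$ such that
\begin{equation}\label{eq:aligned}
d_\fc(G_s,G_t)+d_\fc(G_t,G_u)\le d_\fc(G_s,G_u)+C\qquad\text{whenever }s\le t\le u.
\end{equation}
We conclude as in \cite[Lemma 3.4]{DT2}. If $d_\fc(G_s,G_u)\le2C$, then by \eqref{eq:aligned} the subpath from $s$ to $u$ has projection of diameter at most $6C$. So Lemma~\ref{lem:proper} provides $N_0$ such that $d_\fc(G_s,G_u)>2C$ whenever $u-s\ge N_0$. By \eqref{eq:aligned} and induction, $d_\fc(G_s,G_u)\ge kC$ whenever $u-s\ge kN_0$. Since $\pi$ is coarsely Lipschitz, the projection is a uniform quasigeodesic.

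For the converse, there are only finitely many $\Out(\free)$--orbits of pairs $(A,G)$ with $G\in\spine$ and $\vol(A\vert G)\le L$. For such a pair, $\pi(G)$ thus lies in a ball about $A$ whose radius depends only on $L$. A $K'$--quasigeodesic spends a bounded time in this ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $\Gamma$ is convex cocompact, then it is undistorted because the orbit map $\Out(\free)\to\fc$ is Lipschitz. Its infinite order elements are loxodromic on $\fc$, and so they are fully irreducible.

Conversely, suppose that $\Gamma$ is undistorted and purely fully irreducible. The group $\Out(\free)$ has a torsion-free subgroup of some finite index $\iota$ \cite{BT}. The stabilizer in $\Gamma$ of a proper free factor has no infinite order element, so it has order at most $\iota$. Let $\nu(L)$ be the finite number of conjugacy classes of free factors $B$ with $\vol(B\vert R)\le L$. Since $\vol(A\vert gR)=\vol(g\inv A\vert R)$, for each proper free factor $A$ there are at most $\iota\nu(L)$ elements $g\in\Gamma$ with $\vol(A\vert gR)\le L$.

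Hence every geodesic $(g_t)$ in the Cayley graph of $\Gamma$ gives an $\iota\nu$--transient sequence $(g_tR)$. As $\Gamma$ is undistorted, these sequences are uniform quasigeodesics in $\spine$. By Theorem~\ref{th:paths} they project to uniform quasigeodesics in $\fc$. Thus $\Gamma$ qi-embeds into $\fc$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cs}]
Combine Theorem~\ref{th:main} with Theorem~\ref{th:DT}(1).
\end{proof}

\section{Hyperbolic extensions}\label{sec:extensions}

Let $1\to\free\to E\overset{p}{\to}Q\to1$ be an extension in which $E$ is hyperbolic. Let $\chi\colon Q\to\Out(\free)$ be the induced homomorphism and let $\Gamma$ be its image. The following lemma is a form of the familiar flaring of hyperbolic extensions, and we include a short proof.

\begin{lemma}\label{lem:undistorted}
The homomorphism $\chi$ is a quasi-isometric embedding. In particular, its kernel is finite and $\Gamma$ is undistorted.
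\end{lemma}
\begin{proof}
Choose a finite generating set of $E$ that contains a basis of $\free$, and use its image to generate $Q$. Let the Cayley graph of $E$ be $\delta$--hyperbolic. Fix a nontrivial $a\in\free$. The subgroup $\langle a\rangle$ is an undistorted infinite cyclic subgroup of $E$. For $h\in E$, the closest point projections of $h$ and $a^kh$ to $\langle a\rangle$ differ by $a^k$. Hence there are $k$ and $C$, independent of $h$, such that every geodesic from $h$ to $a^kh$ passes within $C$ of $\langle a\rangle$.

Let $g\in Q$, and let $n$ be the word length of $\chi(g)$ in $\Out(\free)$. Multiplying fixed lifts of the generators, we obtain a representative $\Psi\in\Aut(\free)$ of $\chi(g)$ such that $z=\Psi(a^k)$ has length at most $k\lambda^n$ in $\free$, for a constant $\lambda$. The automorphism $\Psi$ is conjugation by some $\tilde g\in p\inv(g)$, so $z=\tilde ga^k\tilde g\inv$.

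Take $h=\tilde g\inv$ above and translate by $\tilde g$. We see that a geodesic of $E$ from $1$ to $z$ has a vertex $y$ within $C$ of $\tilde g\langle a\rangle\subset p\inv(g)$. On the other hand, $1$ and $z$ are joined within $\free$ by a path of length at most $k\lambda^n$. By \cite[Proposition III.H.1.6]{BH}, $y$ is within $\delta\log_2(k\lambda^n)+2$ of $\free=p\inv(1)$. Since $p$ is $1$--Lipschitz,
\[|g|_Q\le\delta\log_2(k\lambda^n)+C+2.\]
The right side is linear in $n$. As $\chi$ is Lipschitz, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:extensions}]
The group $\Gamma$ is purely atoroidal, since $E$ contains no $\Z\oplus\Z$. So (1), (2) and (3) are equivalent by Theorem~\ref{th:DT}. The natural surjection $E\to E_\Gamma$ has finite kernel by Lemma~\ref{lem:undistorted}, and it is therefore a quasi-isometry. Thus (2) implies (4) by Theorem~\ref{th:DT}(2). Clearly (4) implies (5).

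Suppose that (6) fails, so that some $\chi(g)$ of infinite order fixes the conjugacy class of a proper free factor $A$. Then some lift of $g$ normalizes $A$, and no nonzero power of this lift lies in $\free$. So $A$ has infinite index in its normalizer in $E$. This cannot happen for an infinite quasiconvex subgroup of a hyperbolic group \cite[\S III.$\Gamma$.3]{BH}. Hence (5) implies (6).

Finally, $\Gamma$ is finitely generated and is undistorted by Lemma~\ref{lem:undistorted}. So (6) implies (1) by Theorem~\ref{th:main}.
\end{proof}

\end{document}
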